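\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[T1]{fontenc}

\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\def\O{\mathcal{O}}
\def\Os{\mathcal{O}^{*}}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{mainthm}{Theorem}

\title[The number of parts of Plancherel random partitions]{The number of parts of Plancherel random partitions: Chen's log-concavity conjecture for large $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Chen conjectured in 2008 that the number of parts of a Plancherel random partition of $n$ has a log-concave distribution. This number is distributed as the length of the longest increasing subsequence of a uniform random permutation of $[n]$. Baslingker, Krishnapur and Madiman proved the analogous statement for the Poissonized Plancherel measure. We prove the conjecture itself for all sufficiently large $n$, with strict inequalities in the whole range $1<k<n$; in particular, the distribution is unimodal. The proof combines the discrete Painlev\'e II equation, a Laplace inversion along a vertical line, and a monotone recursion for the coefficients of products of Bessel functions. It also shows that Bornemann's Stirling-type formula for the distribution function holds with a relative error that tends to $0$ uniformly in $k$.
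\end{abstract}
\maketitle

\section{Introduction}
The Plancherel measure on the partitions of $n$ links the representation theory of the symmetric group with random permutations and random matrices. Its limit shape, its local statistics and the fluctuations of its longest rows are well understood \cite{BDJ,BOO,Joh01,LS,VK}. Many of these results are proved by Poissonization: the size is made random, the model becomes determinantal, and one returns to a fixed size at the end. The return is harmless at leading order, but not always at finer scales. For example, Han and Xiong \cite{HX} recently obtained the complete asymptotic expansion of the expected number of distinct parts, and it contains an oscillating term whose amplitude is $e^8$ times the Poissonized one.

We study a question of this finer kind about the number of parts $\ell(\la)$. Let $f_\la$ be the number of standard Young tableaux of shape $\la$, and let $\la_{(n)}$ be a random partition of $n$ that equals $\la$ with probability $(f_\la)^2/n!$. Put
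$$
N_{n,k}:=\sum_{|\la|=n,\ \ell(\la)=k}(f_\la)^2,\qquad\text{so that}\qquad \mathbb P\bigl(\ell(\la_{(n)})=k\bigr)=\frac{N_{n,k}}{n!}.
$$
By conjugation, $\ell(\la)=k$ may be replaced by $\la_1=k$. By the Robinson--Schensted correspondence, $N_{n,k}$ counts the permutations of $[n]$ whose longest increasing subsequence has length $k$.

\subsection{The distribution of the number of parts.}
Baik, Deift and Johansson \cite{BDJ} proved that $(\ell(\la_{(n)})-2\sqrt n)/n^{1/6}$ converges to the Tracy--Widom law of the Gaussian Unitary Ensemble. They used the de-Poissonization lemma of Johansson \cite{Joh98}, and Bornemann \cite{Bor2} later refined their theorem to an asymptotic expansion. For fixed $k$, the growth of $N_{n,k}$ was found by Regev \cite{Reg}. Using Hayman's method \cite{Hay}, Bornemann \cite{Bor1} derived a Stirling-type formula for $\mathbb P(\ell(\la_{(n)})\le k)$ with $k$ fixed, and observed numerically that it stays accurate when $k$ grows with $n$.

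\subsection{Log-concavity.}
The following conjecture is about the shape of the whole sequence $N_{n,1},\dots,N_{n,n}$.

\begin{con}[Chen \cite{Chen}]\label{con:chen}
For all $1<k<n$, we have $N_{n,k-1}N_{n,k+1}\le N_{n,k}^2$.
\end{con}

B\'ona, Lackner and Sagan \cite{BLS} proved versions of it in which $\la$ is restricted to hooks or to shapes with two rows. Gao, Xie and Yang \cite{GXY} studied refinements in terms of Schur positivity. The closest earlier result is due to Baslingker, Krishnapur and Madiman \cite{BKM}, who proved log-concavity when the size of the partition is a Poisson random variable. Their theorem does not imply the conjecture, because conditioning on the size need not preserve log-concavity. Nor do the limit theorems imply it. Near the mean, the ratio $N_{n,k-1}N_{n,k+1}/N_{n,k}^2$ differs from $1$ only by a quantity of order $n^{-1/3}$, and the conjecture also covers values of $k$ whose probability is as small as $1/n!$.

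\subsection{Main results.}
We prove Conjecture~\ref{con:chen} for all but finitely many $n$.

\begin{mainthm}[Log-concavity]\label{mth:lc}
There is an integer $n_0$ such that, for every $n\ge n_0$ and every $1<k<n$,
$$
N_{n,k-1}\,N_{n,k+1}<N_{n,k}^2 .
$$
\end{mainthm}

In particular, $\ell(\la_{(n)})$ has a unimodal distribution for $n\ge n_0$; to our knowledge, this was not known either. We have not computed $n_0$, so the conjecture remains open for $n<n_0$.

The same estimates give one asymptotic formula that is valid for all $k$. Let
\begin{equation}\label{eq:Dk}
D_k(\zeta):=\sum_{\ell(\la)\le k}\Bigl(\frac{f_\la}{|\la|!}\Bigr)^2\zeta^{2|\la|},
\end{equation}
where the sum is over partitions of all sizes. Thus $D_0=1$.

\begin{mainthm}[A uniform formula]\label{mth:stirling}
Let $z=z_{n,k}$ be the positive root of $zD_k'(z)=2nD_k(z)$. As $n\to\infty$, uniformly in $k\ge1$,
$$
\mathbb P\bigl(\ell(\la_{(n)})\le k\bigr)=\frac{n!\,D_k(z)^2}{z^{2n+1}\sqrt{2\pi D_{k-1}(z)D_{k+1}(z)}}\,\bigl(1+o(1)\bigr).
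$$
\end{mainthm}

The right-hand side is the Stirling-type formula of \cite{Bor1}. What is new is the uniformity of the relative error.

Both theorems are proved in Section~\ref{sec:proofs}, after three ranges of $k$ have been treated separately. For $k\le\eps\sqrt n$, a variance identity determines the probabilities up to a factor close to $1$, and this is enough. For $\eps\sqrt n\le k\le2\sqrt n+n^{1/6}\log n$, we make the Poissonized inequality of \cite{BKM} quantitative, by means of a differential identity. We then show that fixing the size uses up only a fraction $n^{-1/6+o(1)}$ of the margin. For larger $k$, the distribution is close to a one-point correlation function, whose differences are log-concave by an exact monotonicity argument.

\subsection{Organization.}
Section~\ref{sec:prelim} collects the facts on Toeplitz determinants that we need. Sections~\ref{sec:few}, \ref{sec:central} and~\ref{sec:many} treat the three ranges of $k$, and Section~\ref{sec:proofs} puts them together. Section~\ref{sec:discussion} discusses the remaining cases and the $\beta$-Plancherel measures.

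\section{Preliminaries}\label{sec:prelim}
Throughout, $\zeta$ is a complex variable and $z$ is a positive real number. The letters $c,C$ denote positive constants that may change from line to line. With $n$ understood, we write
$$
p_k:=\frac{N_{n,k}}{n!^2},\qquad u_k:=p_1+\dots+p_k,\qquad A_k:=D_k-D_{k-1}.
$$
Thus $u_k$ and $p_k$ are the coefficients of $\zeta^{2n}$ in $D_k$ and $A_k$. As $k\to\infty$, we have $D_k(\zeta)\to e^{\zeta^2}$ locally uniformly. The \emph{Poissonized Plancherel measure} with parameter $t=z^2$ gives $\la$ the probability $e^{-t}t^{|\la|}(f_\la/|\la|!)^2$. Under it, each of the events $\ell(\la)=k$ and $\la_1=k$ has probability $e^{-t}A_k(z)$.

\begin{lem}[Baslingker--Krishnapur--Madiman \cite{BKM}]\label{lem:BKM}
For all $z>0$ and $k\ge2$, we have $A_{k-1}(z)A_{k+1}(z)\le A_k(z)^2$.
\end{lem}

Let $I_j$ be the modified Bessel functions. Let $X_k=\operatorname{Tr}(U+U^*)$, where $U$ is a Haar distributed unitary matrix of size $k$. This is a bounded real random variable with a symmetric law. By \cite{Ges,Rains},
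\begin{equation}\label{eq:gessel}
D_k(\zeta)=\det\bigl(I_{i-j}(2\zeta)\bigr)_{1\le i,j\le k}=\mathbb E\bigl[e^{\zeta X_k}\bigr].
\end{equation}
Define the meromorphic functions
$$
x_0:=1,\qquad x_k(\zeta):=\frac{\det\bigl(I_{i-j+1}(2\zeta)\bigr)_{1\le i,j\le k}}{D_k(\zeta)}\qquad(k\ge1).
$$
Up to the sign $(-1)^k$, $x_k$ is the constant term of the $k$-th monic orthogonal polynomial for the weight $e^{2\zeta\cos\theta}$ on the unit circle. The next identities are classical, and \eqref{eq:dP} is the discrete Painlev\'e II equation.

\begin{lem}[\cite{PS,His}; see also \cite{TW,VA}]\label{lem:toeplitz}
For $k\ge1$,
\begin{align}
D_{k-1}D_{k+1}&=(1-x_k^2)\,D_k^2,\label{eq:DJ}\\
k\,x_k&=\zeta\,(1-x_k^2)(x_{k-1}+x_{k+1}),\label{eq:dP}\\
x_k'&=(1-x_k^2)(x_{k-1}-x_{k+1}).\label{eq:flow}
\end{align}
\end{lem}

Combining \eqref{eq:dP} and \eqref{eq:flow} gives, for $k\ge1$, the closed system
\begin{equation}\label{eq:pair}
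x_k'=2(1-x_k^2)x_{k-1}-\frac k\zeta x_k,\qquad x_{k-1}'=\frac{k-1}\zeta x_{k-1}-2(1-x_{k-1}^2)x_k .
\end{equation}
Hence $(\zeta x_kx_{k-1})'=2\zeta(x_{k-1}^2-x_k^2)$. Next, $(\log D_1)'=2x_1$, and \eqref{eq:DJ} and \eqref{eq:flow} give $(\log(D_k/D_{k-1}))'=2x_kx_{k-1}$ by induction on $k$. Summing these two identities, we get
\begin{equation}\label{eq:logD}
(\log D_k)'=2\sum_{j=1}^kx_jx_{j-1},\qquad \bigl(\zeta(\log D_k)'\bigr)'=4\zeta(1-x_k^2).
\end{equation}

Now let $\zeta=z>0$. By the Cauchy--Binet formula, the numerator of $x_k$ is the sum of the positive terms $f_\la f_\mu z^{|\la|+|\mu|}/(|\la|!\,|\mu|!)$ over $\ell(\la)\le k$, where $\mu=\la+(1^k)$. Together with \eqref{eq:DJ} and $D_k\to e^{z^2}$, this shows that
\begin{equation}\label{eq:prod}
0<x_k<1,\qquad \frac{D_{k-1}}{D_k}=\prod_{j\ge k}(1-x_j^2)\qquad(k\ge1).
\end{equation}
In particular $x_k\to0$. Letting $k\to\infty$ in \eqref{eq:logD} gives $\sum_{j\ge1}x_jx_{j-1}=z$. Put
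$$
T_k:=\sum_{j>k}x_jx_{j-1},\qquad V_k:=\frac{x_{k-1}+x_{k+1}}{x_k}=\frac{k}{z(1-x_k^2)}.
$$

\begin{lem}\label{lem:basic}
Let $z>0$ and $k\ge1$.

\textup{(a)} We have $T_k=z\bigl(x_{k-1}^2+x_k^2-x_{k-1}^2x_k^2\bigr)-k\,x_{k-1}x_k$.

\textup{(b)} The sequence $x_0,x_1,x_2,\dots$ is strictly decreasing.

\textup{(c)} We have $1-x_k^2\le(k+Ck^{1/3})/(2z)$, where $C$ is an absolute constant.
\end{lem}

\begin{proof}
(a) By \eqref{eq:dP}, the right-hand side decreases by $x_kx_{k+1}$ when $k$ is replaced by $k+1$. It tends to $0$ along a subsequence, because $\sum_kx_kx_{k-1}$ converges.

(b) Suppose that $x_{k+1}\ge x_k$. Choose $i\in[1,k]$ at which the minimum over $[0,k]$ is attained, and $j>k$ at which the maximum over $[k,\infty)$ is attained. Then $i$ is a local minimum and $j$ is a local maximum, so $V_i\ge2\ge V_j$. But $j>i$ and $x_j\ge x_i$ give $V_j>V_i$, a contradiction.

(c) Let $l=\lceil k^{1/3}\rceil+1$. Multiply $x_{j-1}+x_{j+1}=V_jx_j$ by $\phi_j=\sin\frac{\pi(j-k+1)}{l+1}$ and sum over $k\le j<k+l$. This gives $\sum V_jx_j\phi_j\ge2\cos\frac{\pi}{l+1}\sum x_j\phi_j$. So $V_j\ge2\cos\frac\pi{l+1}$ for one of these $j$. By (b),
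$$
1-x_k^2\le1-x_j^2\le\frac{k+l}{2z\cos\frac{\pi}{l+1}}\le\frac{k+Ck^{1/3}}{2z}.\qedhere
$$
\end{proof}

The function $z(\log D_k)'(z)$ increases from $0$ to $\infty$, so the root $z_{n,k}$ of Theorem~\ref{mth:stirling} is well defined. At $z=z_{n,k}$, formulas \eqref{eq:logD} and \eqref{eq:dP} and Lemma~\ref{lem:basic}(a) give
\begin{equation}\label{eq:saddle}
n=z\sum_{j=1}^kx_jx_{j-1}=z^2-zT_k=z^2(1-x_k^2)(1+x_{k-1}x_{k+1}).
\end{equation}
In particular $z\ge n/k$ and $z\ge\sqrt n$. By \eqref{eq:DJ}, Theorem~\ref{mth:stirling} says that $u_k\sim\widehat u_k$ uniformly in $k$, where
$$
\widehat u_k:=\frac{D_k(z)}{z^{2n+1}\sqrt{2\pi(1-x_k^2)}}\qquad(z=z_{n,k}).
$$

\section{Partitions with few parts}\label{sec:few}

\begin{prop}\label{prop:few}
There is an absolute constant $\eps_0\in(0,1)$ such that, for $1\le k\le\eps_0\sqrt n$, we have $u_k=\widehat u_k\bigl(1+\O(k^2/n)\bigr)$ and, if $k\ge2$, also $p_{k-1}p_{k+1}<p_k^2$.
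\end{prop}

\begin{proof}
Let $z=z_{n,k}$ and $\chi=x_{k-1}x_{k+1}$. By Lemma~\ref{lem:basic} and $z\ge n/k$, both $1-\chi$ and $1-x_k^2$ are at most $1-x_{k+1}^2\le Ck^2/n$. Choose $\eps_0$ so that this bound is at most $\frac15$.

Let $\mathbb E_z$ be the expectation under the law of $X_j$ tilted by $e^{zX_j}/D_j(z)$, and put $W_j=zX_j/(2n)-1$. Let $\omega(\theta)=\bigl((1+\theta)e^{-\theta}\bigr)^{2n}$ for $\theta>-1$, and $\omega(\theta)=0$ otherwise. By \eqref{eq:gessel} and the symmetry of $X_j$,
\begin{equation}\label{eq:tilt}
u_j=\frac{2\,\mathbb E[X_j^{2n};X_j>0]}{(2n)!}=\kappa\,D_j(z)\,\mathbb E_z[\omega(W_j)],\qquad \kappa:=\frac{2\,(2n/e)^{2n}}{(2n)!\,z^{2n}} .
\end{equation}
We have $1-2n\theta^2\le\omega(\theta)\le1$ for all $\theta$. Indeed, $\log(1+\theta)-\theta\ge-\theta^2$ for $|\theta|\le\frac12$, and the lower bound is trivial otherwise.

The choice of $z$ gives $\mathbb E_z[W_k]=0$. Hence, by \eqref{eq:logD} and \eqref{eq:saddle},
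$$
2n\,\mathbb E_z[W_k^2]=\frac{z^2(\log D_k)''}{2n}=\frac{4z^2(1-x_k^2)-2n}{2n}=\frac{1-\chi}{1+\chi}\le1-\chi .
$$
Therefore $u_k\ge\chi\kappa D_k(z)$, while $u_j\le\kappa D_j(z)$ for every $j$. By \eqref{eq:DJ} and \eqref{eq:prod},
$$
\frac{u_{k-1}}{u_k}\le\frac{1-x_k^2}{\chi}\le\frac14,\qquad
\frac{u_{k-1}u_{k+1}}{u_k^2}\le\frac{1-x_k^2}{\chi^2}\le\frac5{16}.
$$
So $p_{k-1}p_{k+1}\le\frac5{16}u_k^2<\frac9{16}u_k^2\le p_k^2$.

Finally, $\kappa=(\pi n)^{-1/2}z^{-2n}(1+\O(1/n))$ by Stirling's formula, and $2\pi z^2(1-x_k^2)=2\pi n/(1+\chi)$ by \eqref{eq:saddle}. This gives the estimate for $u_k$.
\end{proof}

\section{The central range}\label{sec:central}
The aim of this section is the following result.

\begin{prop}\label{prop:central}
Fix $\eps\in(0,1)$. For $n$ large enough and $\eps\sqrt n\le k\le2\sqrt n+n^{1/6}\log n$, we have
$$
p_{k-1}p_{k+1}<p_k^2\qquad\text{and}\qquad u_k=\widehat u_k\bigl(1+\O(n^{-1/7})\bigr).
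$$
\end{prop}

In this section, $k$ is large and all constants may depend on $\eps$. We first locate $z=z_{n,k}$:
\begin{equation}\label{eq:range}
\frac k2-k^{1/3}\log k\le z\le\Lambda k,
\end{equation}
where $\Lambda$ is a constant. The lower bound is clear from $z\ge\sqrt n$ if $k\le2\sqrt n$. Otherwise it follows from $\sqrt n\ge\frac12(k-n^{1/6}\log n)$ and $n<k^2$. For the upper bound, suppose that $z\ge Ck$ with $C$ large. Then $x_j^2\ge\frac12$ for $j\le k$ by Lemma~\ref{lem:basic}, so \eqref{eq:saddle} gives $z\le2n/k\le2k/\eps^2$.

We use the notation
$$
a=x_{k-1},\quad b=x_k,\quad P=ab,\quad r=e^{\eta}=\frac ba,\quad y=\frac{D_{k-1}}{D_k},\quad w=1-y=\frac{A_k}{D_k},\quad G=\frac{Py}{w}.
$$
By \eqref{eq:pair} and \eqref{eq:logD},
\begin{equation}\label{eq:ode}
\begin{aligned}
\frac{P'}P&=-4\sinh\eta-\frac1\zeta, &\qquad \eta'&=4\cosh\eta-4P-\frac{2k-1}\zeta,\\
w'&=-y'=2Py, &\qquad \frac{G'}G&=\frac{P'}P-2P-2G .
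\end{aligned}
\end{equation}
On the positive axis, Lemma~\ref{lem:basic}(a) reads
\begin{equation}\label{eq:T}
T:=T_k=zP\Bigl(2\cosh\eta-P-\frac kz\Bigr),\qquad\text{so that}\qquad \eta'=\frac{2T}{zP}-2P+\frac1z .
\end{equation}
Using \eqref{eq:DJ} at $k$ and at $k-1$, we find
\begin{equation}\label{eq:R}
R_+:=\frac{A_{k+1}}{A_k}=\frac{w-b^2}{yw}=\frac{1-r(P+G)}{y},\qquad
R_-:=\frac{A_{k-1}}{A_k}=\frac{y(w+ya^2)}{w}=y\Bigl(1+\frac Gr\Bigr).
\end{equation}
The small parameter is
$$
h:=k^{-1/3}\sqrt{\log k}.
$$
We write $\Os(\Xi)$ for a quantity bounded in modulus by $k^{o(1)}\Xi$, uniformly in the other parameters.

\subsection{Estimates on the real axis.}

\begin{lem}\label{lem:real}
Let $\frac k2-2k^{1/3}\log k\le z\le\Lambda k$. Then, at the point $z$:
\begin{itemize}
\item[(i)] $\bigl|1-b^2-\frac k{2z}\bigr|\le Ch^2$, and in particular $1-b^2\ge c$;
\item[(ii)] $-Ch\le\eta<0$;
\item[(iii)] $T\ge cP/h$, $\ 0<G\le Ch$, and $w\le P+T$;
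\item[(iv)] $x_{k+1}\ge\exp\bigl(-C(\log k)^{3/2}\bigr)$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{An upper bound for $V_j$.} We claim that
\begin{equation}\label{eq:V}
V_j\le2+C_1h^2\qquad\text{for}\quad k/2\le j\le k+2k^{1/3},
\end{equation}
for some constant $C_1\ge1$. If $x_j\le h$, this follows from $j/z\le2+Ch^2$.

Let $x_j>h$ and $l=\lceil k^{1/3}\log k\rceil$. Since the sequence $(x_i)$ decreases, $V_i\ge(1-l/j)V_j$ for $j-l\le i\le j$. Suppose that $(1-l/j)V_j\ge2\cosh h$. Then $x_{j-1}/x_j\ge V_j-1\ge\cosh h$. The recurrence $x_{i-1}/x_i=V_i-x_{i+1}/x_i$ gives, by induction on $d$,
$$
\frac{x_{j-d-1}}{x_{j-d}}\ge\frac{\cosh((d+1)h)}{\cosh(dh)}\qquad(0\le d<l).
$$
Hence $x_{j-l}\ge h\cosh(lh)>1$, which is impossible. So $(1-l/j)V_j<2\cosh h$, and \eqref{eq:V} follows because $l/j=\O(h^2)$.

The case $j=k$ of \eqref{eq:V}, together with Lemma~\ref{lem:basic}(c), proves (i).

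\emph{Ratios of consecutive terms.} Let $\delta_j=1-x_j/x_{j-1}\in(0,1)$. Since $V_j=1-\delta_{j+1}+(1-\delta_j)^{-1}$, we get $\delta_{j+1}\ge\delta_j+\delta_j^2-C_1h^2$ in the range of \eqref{eq:V}.

Suppose that $\delta_j^2\ge2C_1h^2$ for some $j\in[k/2,k+k^{1/3}]$. Then $\delta_{i+1}\ge\delta_i+\frac12\delta_i^2$, and so $1/\delta_{i+1}\le1/\delta_i-\frac13$, for all $i\ge j$ in the range of \eqref{eq:V}. After at most $3/h$ steps we would get $1/\delta_i<1$. This is impossible, and $3/h<k^{1/3}$. Therefore
\begin{equation}\label{eq:harnack}
x_j\ge(1-Ch)\,x_{j-1}\qquad\text{for}\quad k/2\le j\le k+k^{1/3}.
\end{equation}
This proves (ii).

It also gives $x_j\ge ca$ for $k\le j\le k+1/h$, so that $T\ge cP/h$. By \eqref{eq:prod} and Lemma~\ref{lem:basic}(b),
$$
\frac wy=\frac1y-1\ge\sum_{j\ge k}x_j^2\ge T,\qquad w\le\sum_{j\ge k}x_j^2\le P+T .
$$
This proves (iii).

Finally, let $j=\lfloor k-5k^{1/3}\log k\rfloor$. Then $x_j^2\ge1/k$ by Lemma~\ref{lem:basic}(c). Applying \eqref{eq:harnack} at most $6k^{1/3}\log k$ times gives (iv).
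\end{proof}

\subsection{The margin in the Poissonized inequality.}
The next lemma is a quantitative form of Lemma~\ref{lem:BKM}. From now on, $z$ satisfies \eqref{eq:range}, and$$
P_0:=P(z),\qquad H:=P_0+h^2 .
$$

\begin{lem}\label{lem:margin}
We have $1-R_+(z)R_-(z)\ge cH/(\log k)^3$.
\end{lem}

\begin{proof}
By \eqref{eq:R},
\begin{equation}\label{eq:M}
1-R_+R_-=\frac{PM}{w^2},\qquad\text{where}\quad M:=w\Bigl(r-\frac yr\Bigr)+yP .
\end{equation}
Drop the term $yP$ and use Lemma~\ref{lem:real}. At $z$, this gives
$$
1-R_+R_-\ge rP+G\Bigl(r-\frac1r\Bigr)\ge\frac{P_0}2-Ch^2 .
$$
This proves the lemma if $P_0\ge C_2h^2$ for a large constant $C_2$.

Suppose that $P_0<C_2h^2$. We work on the interval $[z-1/h,z]$, where Lemma~\ref{lem:real} applies. On it, $P'/P$ and $w'/w=2G$ are $\O(h)$, so $P$ and $w$ stay within constant factors of their values at $z$. In particular $b^2\le P=\O(h^2)$. By Lemma~\ref{lem:real}(i) and (ii), the bracket in \eqref{eq:T} is then $\O(h^2)$. Hence
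\begin{equation}\label{eq:wbound}
w\le P+T\le Ckh^2P\le Ckh^4 .
\end{equation}
Differentiate $M$ by \eqref{eq:ode}, and then substitute the formula \eqref{eq:T} for $\eta'$:
\begin{align*}
M'&=w\Bigl(r+\frac yr\Bigr)\eta'+\frac{4Pyw}{r}-2yP^2-\frac{yP}{\zeta}\\
&=w\Bigl(r+\frac yr\Bigr)\Bigl(\frac{2T}{\zeta P}+\frac1\zeta\Bigr)+2wP\Bigl(\frac yr-r\Bigr)-2yP^2-\frac{yP}\zeta .
\end{align*}
The first term in the last line is at least $cw/(kh)$, by Lemma~\ref{lem:real}(iii). Since $r<1$, the second term is at least $-2w^2P\ge-Cwkh^6$. Since $yP=Gw\le Chw$, the last two terms are $\O(wh^3)$.

Both $kh^6$ and $h^3$ are $k^{-1+o(1)}$, whereas $1/(kh)=k^{-2/3+o(1)}$. Therefore $M'\ge cw/(kh)$ on the whole interval. By Lemma~\ref{lem:BKM} and \eqref{eq:M}, we have $M(z-1/h)\ge0$. So $M(z)\ge cw(z)/(kh^2)$. By \eqref{eq:M} and \eqref{eq:wbound},
$$
1-R_+(z)R_-(z)\ge\frac{cP_0}{kh^2\,w(z)}\ge\frac{c}{k^2h^4}=\frac{c\,h^2}{(\log k)^3}.
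$$
Since $H\le(C_2+1)h^2$ in this case, the proof is complete.
\end{proof}

\subsection{Estimates in a complex disc.}
Put $Y:=(\log k)^{9/10}$. The exponent is chosen so that $e^{CY}=k^{o(1)}$, while $Y^2$ is much larger than $(\log k)^{3/2}$.

\begin{lem}\label{lem:complex}
Let $z=z_{n,k}$ and $\nu=1-x_k(z)^2$. For real $v$ with $|v|\le Y$,
\begin{equation}\label{eq:gauss}
\frac{A_k(z+iv)}{A_k(z)}\Bigl(1+\frac{iv}z\Bigr)^{-2n-1}=e^{-2\nu v^2}\bigl(1+\Os(h)\bigr),
\end{equation}
and the same holds with $D_k$ in place of $A_k$. Moreover, there are real numbers $\beta_\pm=\Os(H)$ such that
\begin{equation}\label{eq:Rcomplex}
R_\pm(z+iv)=R_\pm(z)\,e^{i\beta_\pm v}\bigl(1+\Os(hH)\bigr).
\end{equation}
\end{lem}

\begin{proof}
\emph{Continuation of the solution.} Write $P=P_0e^\xi$. Then \eqref{eq:ode} contains a closed holomorphic system for $(\xi,\eta,G)$, which we solve in the disc $|\zeta-z|\le Y$. By Lemma~\ref{lem:real}(i) and (ii),
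$$
4-4P_0-\frac{2k-1}\zeta=\O(h^2+hP_0)
$$
in this disc. So, as long as $\sigma:=|\xi|+|\eta|+|G|\le1$, we have
\begin{equation}\label{eq:first}
|\xi'|\le C\Bigl(|\eta|+\frac1k\Bigr),\qquad |\eta'|\le C\bigl(|\eta|^2+P_0|\xi|+h^2+hP_0\bigr),\qquad |G'|\le C|G| .
\end{equation}
At the centre, $\sigma\le Ch$. Gronwall's inequality along each radius gives $\sigma\le Che^{CY}=\Os(h)$. Hence the solution is holomorphic in the whole disc. By analytic continuation, it agrees there with the meromorphic functions $P$, $r$ and $G$.

\emph{Derivatives.} From \eqref{eq:ode} and \eqref{eq:first},
$$
\xi'=\Os(h),\qquad P'=\Os(hP_0),\qquad \eta',\,G',\,\xi''=\Os(h^2+hP_0).
$$
Differentiating once more gives
\begin{align*}
P''&=P(\xi''+\xi'^2),\qquad\qquad \eta''=4\eta'\sinh\eta-4P'+\frac{2k-1}{\zeta^2},\\
G''&=G'(\xi'-2P-2G)+G(\xi''-2P'-2G').
\end{align*}
Since $P_0<1$ and $1/k\le h^3$, each of these three quantities is $\Os(h^3+hP_0)=\Os(hH)$.

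\emph{Proof of \eqref{eq:Rcomplex}.} In \eqref{eq:R}, the factors $1-r(P+G)=\nu+\Os(h)$ and $1+G/r=1+\Os(h)$ are bounded away from $0$. Also $(\log y)'=-2P$. By the bounds above,
$$
(\log R_\pm)'=\Os(H),\qquad(\log R_\pm)''=\Os(hH)
$$
in the disc. Taylor's formula gives \eqref{eq:Rcomplex}, with the real numbers $\beta_\pm=(\log R_\pm)'(z)$.

\emph{Proof of \eqref{eq:gauss}.} By \eqref{eq:logD} and $b^2=Pr$, the function $\zeta(\log D_k)'$ is holomorphic in the disc, and it equals $2n+\O(kY)$ there. So $\Psi:=\log D_k-(2n+1)\log\zeta$ is holomorphic, $\Psi'(z)=-1/z$, and
$$
\Psi''=4(1-b^2)-\frac{\zeta(\log D_k)'-2n-1}{\zeta^2}=4\nu+\Os(h).
$$
Hence $\Psi(z+iv)-\Psi(z)=-2\nu v^2+\Os(h)$, which is the claim for $D_k$. The claim for $A_k=wD_k$ follows, because $(\log w)'=2G=\Os(h)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:central}.}
For real $X$, we have
$$
\frac1{2\pi}\int_{\mathbb R}\frac{e^{X(z+iv)}}{(z+iv)^{2n+1}}\,dv=\frac{\max(X,0)^{2n}}{(2n)!}.
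$$
By \eqref{eq:gessel} and the first equality in \eqref{eq:tilt}, it follows that
\begin{equation}\label{eq:inversion}
u_j=\frac1\pi\int_{\mathbb R}\frac{D_j(z+iv)}{(z+iv)^{2n+1}}\,dv .
\end{equation}
We use the same point $z=z_{n,k}$ for $j=k-1,k,k+1$. Then
$$
p_j=\frac{A_j(z)}{\pi z^{2n+1}}\,\mathcal I_j,\qquad
\mathcal I_j:=\int_{\mathbb R}\frac{A_j(z+iv)}{A_j(z)}\Bigl(1+\frac{iv}z\Bigr)^{-2n-1}dv .
$$
In particular, the $\mathcal I_j$ are real and positive.

\emph{The tails.} By \eqref{eq:gessel}, we have $|D_j(z+iv)|\le D_j(z)$. By \eqref{eq:prod}, we have $A_j(z)\ge x_j^2D_j(z)$. So Lemma~\ref{lem:real}(iv) gives, for $j=k-1,k,k+1$,
$$
\frac{|A_j(z+iv)|}{A_j(z)}\le2\exp\bigl(C(\log k)^{3/2}\bigr).
$$
On the other hand, $n\ge\nu z^2\ge cz^2$ by \eqref{eq:saddle}, so that $\int_{|v|>Y}(1+v^2/z^2)^{-n}dv\le Ce^{-cY^2}$. Hence the range $|v|>Y$ contributes $\O(k^{-10})$ to each $\mathcal I_j$.

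\emph{The central part.} By \eqref{eq:gauss}, we have $\mathcal I_k=\sqrt{\pi/(2\nu)}\,(1+\Os(h))$. By \eqref{eq:Rcomplex},
\begin{align*}
\mathcal I_{k\pm1}-\mathcal I_k&=\int_{-Y}^Ye^{-2\nu v^2}\bigl(1+\Os(h)\bigr)\bigl(e^{i\beta_\pm v}-1+\Os(hH)\bigr)\,dv+\O(k^{-10})\\
&=\int_{-Y}^Ye^{-2\nu v^2}\bigl(\cos(\beta_\pm v)-1\bigr)\,dv+\Os(hH).
\end{align*}
In the second line we used $e^{i\beta_\pm v}-1=\Os(H)$. The last integral is at most $0$. Therefore $\mathcal I_{k\pm1}\le\mathcal I_k\,(1+k^{o(1)}hH)$. By Lemma~\ref{lem:margin},
$$
\frac{p_{k-1}p_{k+1}}{p_k^2}=R_+(z)R_-(z)\,\frac{\mathcal I_{k-1}\mathcal I_{k+1}}{\mathcal I_k^2}
\le\Bigl(1-\frac{cH}{(\log k)^3}\Bigr)\bigl(1+k^{-1/3+o(1)}H\bigr)<1 .
$$

The same computation in \eqref{eq:inversion}, with $D_k$ in place of $A_k$, gives $u_k=\widehat u_k(1+\Os(h))$. Since $h=n^{-1/6+o(1)}$, the proof is complete.\qed

\section{Partitions with many parts}\label{sec:many}
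Put $k_0:=\lceil2\sqrt n+\frac12n^{1/6}\log n\rceil$. In this section we prove the following.

\begin{prop}\label{prop:many}
For $n$ large enough and $k_0<k<n$, we have $p_{k-1}p_{k+1}<p_k^2$.
\end{prop}

Write $J_j=J_j(2\sqrt t)$ for the Bessel functions. Under the Poissonized Plancherel measure with parameter $t$, the set $S(\la)=\{\la_i-i+1:i\ge1\}$ is a determinantal point process with the real symmetric kernel $K(i,j)=\sum_{d\ge0}J_{i+d}J_{j+d}$ \cite{BOO,Joh01}. Its largest point is $\la_1$.

For $4t\le j^2$, the inequality \cite[10.14.5]{DLMF} implies $J_j^2\le\exp\bigl(-\frac23j(1-4t/j^2)^{3/2}\bigr)$. For $t\le n+1$ and $j\ge k_0$, the exponent is at most $-c(\log n)^{3/2}$, and it is at most $-j/2$ once $j>n$. Hence
\begin{equation}\label{eq:tail}
\sum_{j\ge k_0}K(j,j)\le\sum_{j\ge k_0}j\,J_j^2=\O(n^{-20})\qquad(0<t\le n+1).
\end{equation}

\subsection{A monotone recursion.}
Let
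$$
E_j(t):=j!\,t^{-j/2}J_j(2\sqrt t)=\sum_{d\ge0}\frac{j!\,(-t)^d}{d!\,(j+d)!}.
$$
These entire functions tend to $1$ locally uniformly as $j\to\infty$, and they satisfy
\begin{equation}\label{eq:E}
E_j'=-\frac{E_{j+1}}{j+1},\qquad E_j=E_{j+1}-\frac{t\,E_{j+2}}{(j+1)(j+2)} .
\end{equation}
Define $g(i,j,m):=m!\,[t^m]\,e^tE_i(t)E_j(t)$, which is symmetric in $i$ and $j$, and the ratios
$$
q(i,j,m):=\frac{g(i,j,m)}{g(i+1,j,m)},\qquad s(i,j,m):=\frac{g(i,j,m)}{g(i,j,m-1)}\quad(m\ge1).
$$
The coefficient $g(i,j,m)$ is an alternating sum, but its ratios obey a monotone recursion. The induction below is of the type used for independence polynomials at negative fugacity \cite{SS}.

\begin{lem}\label{lem:monotone}
Let $k\ge4$ and $L\ge1$ be integers, put $t=L\,\frac{k+1}{k-3}$, and suppose that $4t\le(k+1)(k+2)$. On the domain $i,j\ge k$, $0\le m\le L$, the following hold.
\begin{itemize}
\item[(i)] We have $g>0$, $\ s\ge\frac{k-3}{k+1}$, and $q(i,j,m)\ge Q_i:=E_i(t)/E_{i+1}(t)\ge\frac12$.
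\item[(ii)] The ratios $q$ and $s$ are non-decreasing in $i$ and in $j$, and non-increasing in $m$.
\item[(iii)] We have $g(k,k,L)\ge E_k(t)^2>0$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{eq:E}, we have $Q_i=1-t/\bigl((i+1)(i+2)Q_{i+1}\bigr)$, and $Q_i\to1$ as $i\to\infty$. Downward induction gives $E_i(t)>0$ and $\frac12\le Q_i\le1$ for all $i\ge k$.

The two relations \eqref{eq:E} give, for $m\ge1$,
\begin{align*}
g(i,j,m)&=g(i,j,m-1)-\frac{g(i+1,j,m-1)}{i+1}-\frac{g(i,j+1,m-1)}{j+1},\\
g(i,j,m)&=g(i+1,j,m)-\frac{m\,g(i+2,j,m-1)}{(i+1)(i+2)} .
\end{align*}
In terms of the ratios, these read
\begin{align}
s(i,j,m)&=1-\frac1{(i+1)\,q(i,j,m-1)}-\frac1{(j+1)\,q(j,i,m-1)},\label{eq:srec}\\
q(i,j,m)&=1-\frac{m}{(i+1)(i+2)\,q(i+1,j,m-1)\,s(i+1,j,m)} .\label{eq:qrec}
\end{align}
For $m=0$ we have $g=q=1$. Suppose that $g>0$ and $q(i,j,\cdot)\ge Q_i$ at level $m-1$. Then \eqref{eq:srec} gives $s\ge1-\frac4{k+1}>0$ at level $m$, so that $g>0$ and $m/s\le t$. Now \eqref{eq:qrec} gives $q(i,j,m)\ge Q_i$. This proves (i).

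The right-hand sides of \eqref{eq:srec} and \eqref{eq:qrec} increase with each of the ratios they contain. They are non-decreasing in the explicit parameters $i$ and $j$, and non-increasing in the explicit parameter $m$. Since $q(i,j,1)\le1=q(i,j,0)$, part (ii) follows by induction on $m$.

For $l>k$, part (i) gives
$$
g(k,k,L)=g(l,l,L)\prod_{i=k}^{l-1}q(i,k,L)\,q(i,l,L)\ge g(l,l,L)\,\frac{E_k(t)^2}{E_l(t)^2}.
$$
Letting $l\to\infty$ proves (iii).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:many}.}
For $k_0\le k\le n$, put $m=n-k$ and
$$
B_k:=[t^n]\,e^tJ_k(2\sqrt t)^2=\frac{g(k,k,m)}{k!^2\,m!}.
$$
If $m\ge1$, we apply Lemma~\ref{lem:monotone} with $L=m$. Its hypothesis holds: since $k(k-3)\ge4n$, the number $t=m+4m/(k-3)$ is at most $n$.

\emph{The numbers $B_k$ are log-concave.} They are positive, and for $k<n$,
$$
\frac{B_k}{B_{k+1}}=\frac{(k+1)^2}{m}\;s(k,k,m)\;q(k,k,m-1)\;q(k,k+1,m-1).
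$$
By Lemma~\ref{lem:monotone}(i), this ratio is at least $(k+1)(k-3)/(4m)\ge1$. When $k$ increases by $1$, $m$ decreases by $1$, so none of the last three factors decreases, by Lemma~\ref{lem:monotone}(ii). The first factor is multiplied by at least $1+1/n$. Hence
\begin{equation}\label{eq:Blc}
B_{k+1}^2\ge\Bigl(1+\frac1n\Bigr)B_kB_{k+2}\qquad(k_0\le k\le n-2).
\end{equation}

\emph{Comparison with $p_k$.} The sum of $(f_\la/n!)^2$ over the partitions of $n$ with $k\in S(\la)$ is $[t^n]\,e^tK(k,k)=B_k+\dots+B_n$. Write it as $p_k+e_k$, where $e_k\ge0$ comes from the partitions with $\la_1>k$. Clearly $e_n=0$.

Let $k<n$, and let $t$ be as above. Two points $k\ne j$ both belong to $S(\la)$ with probability at most $K(k,k)K(j,j)$. Therefore
$$
e_k\le t^{-n}e^t\,K(k,k)\sum_{j>k}K(j,j).
$$
For $j\ge k$, Lemma~\ref{lem:monotone}(i) gives
$$
0<\frac{J_{j+1}}{J_j}=\frac{\sqrt t}{(j+1)Q_j}\le\frac{2\sqrt n}{k+1}\le1-\frac1{\sqrt n}.
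$$
So $K(k,k)\le\sqrt n\,J_k^2$. On the other hand, Lemma~\ref{lem:monotone}(iii) gives
$$
B_k\ge\frac{t^{-k}J_k^2}{m!}=t^{-n}e^tJ_k^2\cdot\frac{e^{-t}t^m}{m!}\ge\frac{c}{\sqrt n}\,t^{-n}e^tJ_k^2 .
$$
The last step is Stirling's formula, together with $(t-m)^2/m=16m/(k-3)^2=\O(1)$. By \eqref{eq:tail}, we conclude that $e_k=\O(n^{-19})B_k$.

\emph{Summation.} Put $p_{n+1}=e_{n+1}=0$ and $\Delta_k:=p_k-p_{k+1}$. Since $B_{k+1}\le B_k$,
$$
\Delta_k=B_k-e_k+e_{k+1}=B_k\bigl(1+\O(n^{-19})\bigr)\qquad(k_0\le k\le n).
$$
By \eqref{eq:Blc}, the sequence $\Delta_{k_0},\dots,\Delta_n$ is positive and log-concave for large $n$. Now consider
$$
\frac{p_k}{\Delta_k}=\sum_{d=0}^{n-k}\frac{\Delta_{k+d}}{\Delta_k}.
$$
When $k$ increases by $1$, no term of this sum increases and one positive term disappears. So $p_k/\Delta_k$ is strictly decreasing for $k\ge k_0$. Hence so is $p_{k+1}/p_k=1-\Delta_k/p_k$.\qed

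\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{mth:lc}]
Apply Proposition~\ref{prop:few} for $k\le\eps_0\sqrt n$, and Proposition~\ref{prop:central} with $\eps=\eps_0$ for $\eps_0\sqrt n\le k\le k_0$. The latter is allowed because $k_0\le2\sqrt n+n^{1/6}\log n$ for large $n$. Proposition~\ref{prop:many} covers $k_0<k<n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mth:stirling}]
Fix $\eps\in(0,\eps_0]$. By Propositions~\ref{prop:few} and~\ref{prop:central}, we have $|u_k/\widehat u_k-1|\le C\eps^2+o(1)$ uniformly for $k\le k_0$, with an absolute constant $C$. Since $\eps$ is arbitrary, it remains to treat $k>k_0$.

Let $n\le z^2\le n+1$. By \eqref{eq:tail}, both $e^{-z^2}D_{k-1}(z)$ and $e^{-z^2}D_k(z)$ are $1-\O(n^{-20})$. By \eqref{eq:prod}, it follows that $\sum_{j\ge k}x_j^2=\O(n^{-20})$, and the same bound holds for $x_k^2$ and for $T_k$. In particular $z^2-zT_k>n$ when $z^2=n+1$. So $n\le z_{n,k}^2\le n+1$, by \eqref{eq:saddle}. Stirling's formula now gives $n!\,\widehat u_k\to1$.

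Finally, the Poissonized measure with parameter $n$ gives probability at least $c/\sqrt n$ to the event $|\la|=n$. So \eqref{eq:tail} also gives $1-n!\,u_k=\O(n^{-19})$. Both estimates are uniform in $k>k_0$.
\end{proof}

\section{Discussion and future work}\label{sec:discussion}

\subsection{The remaining values of $n$.}
The proof uses no compactness argument, so $n_0$ can be computed in principle. Because of the factor $e^{CY}$ in Lemma~\ref{lem:complex}, the resulting value would be far too large for a verification by computer. A proof of Conjecture~\ref{con:chen} for every $n$ needs either much sharper constants or a new exact argument. Lemma~\ref{lem:monotone} is an exact argument for the one-point function, and it would be interesting to have an analogue for the full determinant.

\subsection{The $\beta$-Plancherel measures.}
The $\beta$-Plancherel measure of Baik and Rains \cite{BR} gives $\la$ a weight proportional to $(f_\la)^\beta$. Let $N^{(\beta)}_{n,k}$ be the total weight of the partitions of $n$ with $k$ parts. For $n\geq4$, the last three values are
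$$
N^{(\beta)}_{n,n-2}=\Bigl(\frac{n(n-3)}2\Bigr)^\beta+\Bigl(\frac{(n-1)(n-2)}2\Bigr)^\beta,\qquad N^{(\beta)}_{n,n-1}=(n-1)^\beta,\qquad N^{(\beta)}_{n,n}=1 .
$$
So the ratio $N^{(\beta)}_{n,n-2}N^{(\beta)}_{n,n}/(N^{(\beta)}_{n,n-1})^2$ tends to $2^{1-\beta}$. Hence Theorem~\ref{mth:lc} fails for every $0\le\beta<1$. For $\beta=1$, the numbers $N^{(1)}_{n,k}$ count involutions by their longest increasing subsequence, and their log-concavity was conjectured in \cite{BLS}. These observations and Theorem~\ref{mth:lc} suggest the following.

\begin{con}
For every $\beta\ge1$ and all sufficiently large $n$, the sequence $N^{(\beta)}_{n,1},\dots,N^{(\beta)}_{n,n}$ is log-concave.
\end{con}

For $\beta=1$, the generating functions are expressed through the same orthogonal polynomials \cite{BR}, so the method of this paper may apply. For $\beta\ne1,2$, we know of no substitute for Lemma~\ref{lem:toeplitz}.

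\begin{thebibliography}{99}

\bibitem{BDJ} J.~Baik, P.~Deift and K.~Johansson, \emph{On the distribution of the length of the longest increasing subsequence of random permutations}, J. Amer. Math. Soc. \textbf{12} (1999), 1119--1178.

\bibitem{BR} J.~Baik and E.~M. Rains, \emph{The asymptotics of monotone subsequences of involutions}, Duke Math. J. \textbf{109} (2001), 205--281.

\bibitem{BKM} J.~Baslingker, M.~Krishnapur and M.~Madiman, \emph{Log-concavity in one-dimensional Coulomb gases and related ensembles}, arXiv:2412.15116.

\bibitem{BLS} M.~B\'ona, M.-L. Lackner and B.~E. Sagan, \emph{Longest increasing subsequences and log concavity}, Ann. Comb. \textbf{21} (2017), 535--549.

\bibitem{Bor1} F.~Bornemann, \emph{A Stirling-type formula for the distribution of the length of longest increasing subsequences}, Found. Comput. Math. \textbf{24} (2024), 915--953.

\bibitem{Bor2} F.~Bornemann, \emph{Asymptotic expansions relating to the distribution of the length of longest increasing subsequences}, Forum Math. Sigma \textbf{12} (2024), e36.

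\bibitem{BOO} A.~Borodin, A.~Okounkov and G.~Olshanski, \emph{Asymptotics of Plancherel measures for symmetric groups}, J. Amer. Math. Soc. \textbf{13} (2000), 481--515.

\bibitem{Chen} W.~Y.~C. Chen, \emph{Log-concavity and $q$-log-convexity conjectures on the longest increasing subsequences of permutations}, arXiv:0806.3392.

\bibitem{GXY} A.~L.~L. Gao, M.~H.~Y. Xie and A.~L.~B. Yang, \emph{Schur positivity and log-concavity related to longest increasing subsequences}, Discrete Math. \textbf{342} (2019), 2570--2578.

\bibitem{Ges} I.~M. Gessel, \emph{Symmetric functions and P-recursiveness}, J. Combin. Theory Ser. A \textbf{53} (1990), 257--285.

\bibitem{HX} G.-N. Han and H.~Xiong, \emph{Distinct parts of Plancherel random partitions: exact formulas and complete asymptotic expansions}, arXiv:2611.40999.

\bibitem{Hay} W.~K. Hayman, \emph{A generalisation of Stirling's formula}, J. Reine Angew. Math. \textbf{196} (1956), 67--95.

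\bibitem{His} M.~Hisakado, \emph{Unitary matrix models and Painlev\'e III}, Modern Phys. Lett. A \textbf{11} (1996), 3001--3010.

\bibitem{Joh98} K.~Johansson, \emph{The longest increasing subsequence in a random permutation and a unitary random matrix model}, Math. Res. Lett. \textbf{5} (1998), 63--82.

\bibitem{Joh01} K.~Johansson, \emph{Discrete orthogonal polynomial ensembles and the Plancherel measure}, Ann. of Math. (2) \textbf{153} (2001), 259--296.

\bibitem{LS} B.~F. Logan and L.~A. Shepp, \emph{A variational problem for random Young tableaux}, Adv. Math. \textbf{26} (1977), 206--222.

\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, https://dlmf.nist.gov.

\bibitem{PS} V.~Periwal and D.~Shevitz, \emph{Unitary-matrix models as exactly solvable string theories}, Phys. Rev. Lett. \textbf{64} (1990), 1326--1329.

\bibitem{Rains} E.~M. Rains, \emph{Increasing subsequences and the classical groups}, Electron. J. Combin. \textbf{5} (1998), R12.

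\bibitem{Reg} A.~Regev, \emph{Asymptotic values for degrees associated with strips of Young diagrams}, Adv. Math. \textbf{41} (1981), 115--136.

\bibitem{SS} A.~D. Scott and A.~D. Sokal, \emph{The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma}, J. Stat. Phys. \textbf{118} (2005), 1151--1261.

\bibitem{TW} C.~A. Tracy and H.~Widom, \emph{Random unitary matrices, permutations and Painlev\'e}, Comm. Math. Phys. \textbf{207} (1999), 665--685.

\bibitem{VA} W.~Van Assche, \emph{Orthogonal Polynomials and Painlev\'e Equations}, Cambridge University Press, 2018.

\bibitem{VK} A.~M. Vershik and S.~V. Kerov, \emph{Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tableaux}, Soviet Math. Dokl. \textbf{18} (1977), 527--531.

\end{thebibliography}
\end{document}
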